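\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Stochastic integration in the operator norm]
{Local characteristics and stochastic integration\\ in the operator norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when It\^o integration is possible in the operator norm. For an arbitrary operator-valued Wiener process $Z$ we compute, up to a universal constant, the largest expected norm of $\int_0^1A\ud Z\,B$ over predictable contractions $A$ and $B$. The answer is an explicit functional of the covariance of $Z$, given by an infimum over probability measures on the dyadic scales of rank. If it is finite, then all such integrals are continuous processes of compact operators. Otherwise one of them is almost surely unbounded. The proof gives a family of dimension-free Burkholder-Davis-Gundy inequalities in the operator norm. We show that this family implies every other inequality of the same form whose integrand is measured by a functional with the ideal property.
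\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the operator norm of a stochastic integral. Let $H$ be a separable infinite dimensional Hilbert space, let $(W^i)_{i\geq1}$ be independent Brownian motions, and let $z=(z_i)_{i\geq1}$ be bounded operators on $H$. Consider
\begin{equation}\label{eq:M}
Z_t=\sum_i z_iW^i_t,\qquad M_t=\int_0^tA_s\ud Z_s\,B_s,
\end{equation}
where $A$ and $B$ are bounded predictable $\mathcal L(H)$-valued processes. The matrix entries of $M$ are ordinary It\^o integrals. Is $M_t$ a bounded operator, and how large is its norm?

In a UMD Banach space the size of a martingale can be read off from its local characteristics. A continuous martingale has only one characteristic, its covariation bilinear form $[\![M]\!]$, and the result is as follows \cite{NVW,YBDG}.

\begin{theorem}[van Neerven, Veraar, Weis; Yaroslavtsev]
Let $X$ be a UMD space and $1\leq p<\infty$. Then every continuous $X$-valued local martingale $M$ with $M_0=0$ satisfies
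\[
\E\sup_{t\geq0}\|M_t\|^p\eqsim_{p,X}\E\,\gamma([\![M]\!]_\infty)^p,
\]
where $\gamma(V)$ is the $L^2$-norm of a Gaussian vector with covariance $V$.
\end{theorem}

Yaroslavtsev \cite{Y} proved that general UMD-valued martingales with the same local characteristics have comparable moments, and that the UMD property is necessary for this. Upper bounds survive in spaces with the decoupling property \cite{Y} and in spaces of martingale type $2$ \cite{Pis}. None of this applies to $\mathcal L(H)$ or to the space $\mathcal K(H)$ of compact operators, since both contain $c_0$. This is a well-known obstacle in the study of linear stochastic flows. Goldys and Peszat \cite{GP} point out that there is no theory of stochastic integration in $\mathcal L(H)$, and, following Flandoli \cite{Fl}, integrate in Schatten classes instead.

For $d\times d$ matrices there are general upper bounds which cost a factor $\sqrt{\log d}$. They are due to Oliveira \cite{Ol} and Tropp \cite{Tr11}; see \cite{Ma,PXZ} for continuous time and \cite{Mi,MR,PXZ} for versions with an intrinsic dimension. The logarithm is needed for some covariances and not for others. It is absent from the inequality of Biane and Speicher \cite{BS} for free Brownian motion. For large classes of Gaussian matrices it was removed by Bandeira, Boedihardjo, and van Handel \cite{BBvH}, and Tropp \cite{Tr26} has recently proved a Gaussian comparison theorem for matrix martingales. For the integrals \eqref{eq:M} these results give sufficient conditions only. We will answer the following three questions.
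\begin{itemize}
\item For which $Z$ are all the integrals \eqref{eq:M} bounded operators?
\item How large can $\|M_1\|$ be, up to a universal constant?
\item Which Burkholder-Davis-Gundy inequalities hold in the operator norm?
\end{itemize}

Let $m=(m_k)_{k\geq0}$ be a probability measure on the nonnegative integers. The index $k$ stands for subspaces of dimension $2^k$. For $k\geq0$ and $n\geq1$ put
\begin{equation}\label{eq:mkn}
m(k,n):=m_k+\dots+m_l,\qquad\text{where $l$ is minimal with $l\geq k$ and $2^l\geq n$}.
\end{equation}
Let $s_1\geq s_2\geq\dots$ denote singular values, let $P$ run over orthogonal projections, and define
\begin{equation}\label{eq:def}
\|z\|_m^2:=\max_{y\in\{z,z^*\}}\ \sup_{k\geq0}\ \sup_{\rank P\leq2^k}\ 2^{-k}\sum_{n\geq1}\frac{s_n\bigl(\sum_iy_i^*Py_i\bigr)}{m(k,n)},
\qquad \mm(z):=\inf_m\|z\|_m.
\end{equation}
These quantities depend only on the covariance of $Z$. The form of $\mm$ resembles that of the majorizing measure theorem \cite{Ta}, with ranks in place of distances. Our main result is the following (see Section~\ref{sec:prelim} for the precise meaning of the terms).

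\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that for every noise $z$
\begin{equation}\label{eq:main}
\tfrac14\,\mm(z)\leq\sup_{A,B}\E\Bigl\|\int_0^1A\ud Z\,B\Bigr\|\leq C\,\mm(z),
\end{equation}
where $A$ and $B$ run over elementary predictable contractions. Moreover, the following dichotomy holds.
\begin{enumerate}[\rm(i)]
\item If $\mm(z)<\infty$, then for all bounded predictable $A$ and $B$ the integral \eqref{eq:M} has norm continuous paths in $\mathcal K(H)$, and for $1\leq p<\infty$
\[
\Bigl\|\sup_{t\geq0}\|M_t\|\Bigr\|_{L^p}\leq C\sqrt p\;\mm(z)\Bigl\|\Bigl(\int_0^\infty\|A_s\|^2\|B_s\|^2\ud s\Bigr)^{1/2}\Bigr\|_{L^p}.
\]
\item If $\mm(z)=\infty$, then there are predictable contractions $A$ and $B$ for which $M_1$ is a.s.\ not a bounded operator.
\end{enumerate}
\end{theorem}

Where does \eqref{eq:def} come from? Suppose that a self-adjoint martingale has top eigenspace $P$, and that its other eigenvectors $e_n$ lie at distances $g_n$ below it. Eigenvalue repulsion then moves the top eigenvalues up at the average speed $(\rank P)^{-1}\sum_n\E\|PZ_1e_n\|^2/g_n$. Thus $m$ is a profile of spectral gaps, and $\|z\|_m^2$ is the largest speed that can be generated against this profile.

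The paper is organized as follows. Section~\ref{sec:prelim} contains preliminaries. In Section~\ref{sec:upper} we prove that for each $m$ and for arbitrary predictable coefficients $z(s)$
\begin{equation}\label{eq:BDGintro}
\E\sup_{t\geq0}\Bigl\|\int_0^tz\ud W\Bigr\|^p\lesssim_p\E\Bigl(\int_0^\infty\|z(s)\|_m^2\ud s\Bigr)^{p/2}.
\end{equation}
For every $k$ we follow a smooth substitute for the $2^k$-th eigenvalue, and we combine all of them into one supermartingale. The idea of replacing the largest eigenvalue by a smooth barrier is familiar from \cite{BSS,ALO}. Here a barrier is needed at every scale of rank, and the main point is to control their interaction without losing a logarithm.

In Section~\ref{sec:lower} we prove the converse for an arbitrary family of noises. The integrands are chosen adaptively so as to lift nested eigenspaces one after another. It follows that every inequality of the form \eqref{eq:BDGintro}, with a functional having the ideal property in place of $\|\cdot\|_m$, is a consequence of \eqref{eq:BDGintro} for a suitable $m$ (Corollary~\ref{cor:complete}). The proof of Theorem~\ref{thm:main} is completed in Section~\ref{sec:integrators}.

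In Section~\ref{sec:jumps} we extend the upper bound to martingales with jumps, and we find all operator ideals whose inclusion into $\mathcal L(H)$ has martingale type $2$. In Section~\ref{sec:examples} we compute $\mm$ for several noises. Appendix~\ref{sec:app} contains an approximation lemma.

Two limitations should be mentioned. The inequality \eqref{eq:BDGintro} involves the density of $[\![M]\!]$, so it does not contain Freedman-type bounds in terms of the terminal variance. Also, we do not obtain a two-sided formula in terms of a general L\'evy measure.

\section{Preliminaries}\label{sec:prelim}

The scalars may be real or complex; in the real case ``unitary'' means orthogonal. Projections are orthogonal. The eigenvalues of a self-adjoint matrix are denoted by $\lambda_1\geq\lambda_2\geq\dots$, and $\|\cdot\|_2$ is the Hilbert-Schmidt norm. Constants in $\lesssim$ and $\eqsim$ without subscripts are universal.

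\subsection{Noises and stochastic integrals}
A \emph{noise} is a sequence $z=(z_i)_{i\geq1}$ in $\mathcal L(H)$ such that
\begin{equation}\label{eq:weak}
\sup_{\|e\|=\|f\|=1}\sum_i|\langle z_ie,f\rangle|^2<\infty.
\end{equation}
We write $z^*=(z_i^*)$ and $AzB=(Az_iB)$. An operator $x$ \emph{lives on} a subspace if $x=ExE$, where $E$ is the projection onto this subspace.

A process of operators or of noises is called predictable if all its matrix entries are. For a predictable process of noises $z(s)$, we say that an $\mathcal L(H)$-valued process $M$ is the integral $\int z\ud W$ if for all $e,f\in H$ and $t\geq0$ a.s.
\[
\langle M_te,f\rangle=\sum_i\int_0^t\langle z_i(s)e,f\rangle\ud W^i_s.
\]
If $z(s)=A_szB_s$, we write $\int A\ud Z\,B$.

Let $\mathcal Z$ be a family of noises. An \emph{elementary integral} of $\mathcal Z$ is a sum
\[
\sum_{r=1}^RA_r\bigl(Z^{(r)}_{t_r}-Z^{(r)}_{t_{r-1}}\bigr)B_r,\qquad Z^{(r)}=\sum_iz^{(r)}_iW^i.
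\]
Here the times $0=t_0<\dots<t_R$ and the noises $z^{(r)}\in\mathcal Z$ are deterministic. The operators $A_r$ and $B_r$ are contractions which are measurable with respect to $\sigma(W^i_s:i\geq1,\,s\leq t_{r-1})$ and live on one fixed finite dimensional subspace. Let $\Gamma(\mathcal Z)$ be the supremum of the expected norms of elementary integrals with $t_R\leq1$. For $t_R\leq T$ the supremum is $\sqrt T\,\Gamma(\mathcal Z)$, by scaling. The middle term in \eqref{eq:main} is $\Gamma(z):=\Gamma(\{z\})$.

\subsection{The norms $\|\cdot\|_m$}
We use \eqref{eq:mkn} for all nonnegative sequences $m$, with the conventions $0/0=0$ and $a/0=\infty$ for $a>0$. Put
\begin{equation}\label{eq:def2}
|z|_{m,k}^2:=\sup\ 2^{-k}\sum_{n=1}^N\frac{\sum_i\|Pz_ie_n\|^2}{m(k,n)},
\qquad\|z\|_m:=\sup_{k\geq0}\max\bigl\{|z|_{m,k},|z^*|_{m,k}\bigr\},
\end{equation}
where the first supremum is over projections $P$ of rank at most $2^k$ and finite orthonormal sequences $(e_n)_{n=1}^N$. As $1/m(k,n)$ is nonincreasing in $n$, Ky Fan's maximum principle and summation by parts show that this agrees with \eqref{eq:def}. The form \eqref{eq:def2} also makes sense when $\sum_iz_i^*Pz_i$ is unbounded. The suprema may be restricted to countable sets, so no measurability problems arise.

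\begin{lemma}\label{lem:basic}
Let $m$ be a probability measure.
\begin{enumerate}[\rm(i)]
\item $\|\cdot\|_m$ satisfies the triangle inequality, and $\|AzB\|_m\leq\|A\|\|B\|\|z\|_m$.
\item $\sum_i|\langle z_ie,f\rangle|^2\leq\|z\|_m^2$ for unit vectors $e$ and $f$.
\item If $R$ has finite rank, $0\leq R\leq I$, and $\tr R\leq2^l$, then $\sum_i|\tr Rz_i|^2\leq4^lm_l\|z\|_m^2$ whenever $\|z\|_m<\infty$.
\item $|z|_{m,k}^2\leq2^{-k}m_k^{-1}\sum_{n\leq2^k}s_n\bigl(\sum_iz_iz_i^*\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) $\|\cdot\|_m$ is a supremum of seminorms. Let $A$ and $B$ be contractions. Then $\|PAx\|\leq\|P'x\|$, where $P'$ projects onto the range of $A^*P$. Choose an $N$-dimensional subspace containing $Be_1,\dots,Be_N$. Let $(e'_n)$ be an orthonormal basis of it which diagonalizes the form $q(e)=\sum_i\|P'z_ie\|^2$, with the eigenvalues in decreasing order. By Ky Fan's principle $\sum_{n\leq N'}q(Be_n)\leq\sum_{n\leq N'}q(e'_n)$ for all $N'\leq N$. Summation by parts gives $|AzB|_{m,k}\leq|z|_{m,k}$, and the adjoint is treated in the same way.

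(ii) Take $k=0$ and $N=1$.

(iii) $R$ is a convex combination of projections $P$ of rank at most $2^l$. For those, $\sum_i|\tr Pz_i|^2\leq2^l\sum_i\|Pz_iP\|_2^2\leq4^lm_l\|z\|_m^2$.

(iv) Use $m(k,n)\geq m_k$ and $\sum_{n,i}\|Pz_ie_n\|^2\leq\tr\bigl(P\sum_iz_iz_i^*\bigr)$.
\end{proof}

\subsection{Spectral functions}
Let $f\in C^2(\mathbb R)$. Then $\Psi(Y)=\tr f(Y)$ is a $C^2$ function of a self-adjoint matrix $Y$. If $Y$ has eigenvalues $y_n$ and eigenvectors $e_n$, then by the Daleckii-Krein formula \cite[Theorem V.3.3]{Bh}
\begin{equation}\label{eq:DK}
\Psi'(Y)[x]=\tr f'(Y)x,\qquad\Psi''(Y)[x,x]=\sum_{a,n}\frac{f'(y_a)-f'(y_n)}{y_a-y_n}\,|\langle xe_n,e_a\rangle|^2.
\end{equation}
The quotient means $f''(y_a)$ if $y_a=y_n$.

\section{Upper bounds}\label{sec:upper}

The goal of this section is the following theorem. The filtration may be any one for which $(W^i)$ are independent Brownian motions.

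\begin{theorem}\label{thm:upper}
There is a universal constant $C$ with the following property. Let $m$ be a probability measure, and let $z(s)$ be a predictable process of noises such that
\[
S_t:=\int_0^t\|z(s)\|_m^2\ud s<\infty\quad\text{a.s.\ for all }t\geq0.
\]
Then $M=\int z\ud W$ exists, it has norm continuous paths in $\mathcal K(H)$, and
\begin{equation}\label{eq:BDG}
\Bigl\|\sup_{t\geq0}\|M_t\|\Bigr\|_{L^p}\leq C\sqrt p\,\bigl\|S_\infty^{1/2}\bigr\|_{L^p},\qquad1\leq p<\infty.
\end{equation}
\end{theorem}

The main work lies in the following special case.

\begin{proposition}\label{prop:core}
There is a universal constant $C_0$ with the following property. Assume in addition that all $z_i(s)$ are self-adjoint and live on a fixed subspace $H_0$ of dimension $2^K$, and that $S_\infty\leq1$ a.s. Then
\[
\Prob\Bigl(\sup_{t\geq0}\lambda_1(M_t)\geq C_0\Bigr)\leq\frac1{16}.
\]
\end{proposition}

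\subsection{Weights}
Split the nonnegative integers into the blocks
\[
I_j:=\{k:2^j\leq k+1<2^{j+1}\},\qquad j\geq0,
\]
so that $I_j$ has $2^j$ elements. Put $b_0:=1$ and $b_j:=2^{-j}+2\sum_{k\in I_{j-1}}m_k$ for $j\geq1$. Then $\sum_jb_j\leq4$ and
\begin{equation}\label{eq:b}
b_j\geq2^{-j},\qquad\min_{l\leq k}m_l\leq2^{-j}b_j\quad\text{for }k\in I_j.
\end{equation}
For $k\in I_j$ define
\[
\delta_k^\circ:=m_k+2^{-j}b_j+(b_j+b_{j+1})\mathbf 1_{\{k=\max I_j\}},
\]
and set
\[
\delta_k:=\sup_{l\geq0}2^{-|l-k|/2}\delta^\circ_l,\qquad x_k:=8\sum_{l\geq k}\delta_l.
\]
We have $\sum_k\delta_k^\circ\leq13$, and therefore
\begin{equation}\label{eq:delta}
\delta_k\geq\delta_k^\circ,\qquad\delta_l\leq2^{|l-k|/2}\delta_k,\qquad\sum_k\delta_k\leq76.
\end{equation}

\subsection{Soft eigenvalues}
Fix a smooth function $f$ such that $f=0$ on $(-\infty,0]$, $f'>0$ on $(0,\infty)$, $f'=1$ on $[1,\infty)$, and $0\leq f''\leq2$. Then $(y-1)_+\leq f(y)\leq y_+f'(y)$. For a self-adjoint $Y\in\mathcal L(H_0)$ and $0\leq k\leq K$, let $T_k(Y)$ be the unique real number $T$ with
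\[
\tr f\Bigl(\frac{Y-T}{\delta_k}\Bigr)=2^k.
\]
By the implicit function theorem $T_k$ is of class $C^2$. Since $f(y)\geq(y-1)_+$,
\begin{equation}\label{eq:soft}
\lambda_{2^k}(Y)\leq T_k(Y)+2\delta_k,\qquad\tr\bigl(Y-T_k(Y)-\delta_k\bigr)_+\leq2^k\delta_k.
\end{equation}
For $k,l\in\{0,\dots,K\}$ we say that $l$ \emph{overtakes} $k$ at $Y$ if
\[
T_l(Y)-x_l>T_k(Y)-x_k+\tfrac12|x_l-x_k|.
\]
The next lemma bounds the It\^o drift and the variance of $T_k$ when no distant scale overtakes $k$.

\begin{lemma}\label{lem:local}
Let $h\geq1$ be an integer, and assume that no $l$ with $|l-k|\geq h$ overtakes $k$ at $Y$. Let $z$ be a self-adjoint noise living on $H_0$ with $\|z\|_m\leq1$. Then, with a universal constant $C_1$,
\[
\sum_i\bigl(T_k'(Y)[z_i]\bigr)^2\leq C_116^h\min_{l\leq k}m_l,\qquad\sum_iT_k''(Y)[z_i,z_i]\leq C_116^h.
\]
\end{lemma}

\begin{proof}
Write $T=T_k(Y)$, $T_l=T_l(Y)$, and $\delta=\delta_k$. Let $\lambda_n$ and $e_n$ be the eigenvalues and eigenvectors of $Y$, and put
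\[
y_n:=\frac{\lambda_n-T}\delta,\qquad\nu:=\sum_nf'(y_n),\qquad\rho:=\frac1\nu f'\Bigl(\frac{Y-T}\delta\Bigr).
\]
Differentiating the equation for $T$ and using \eqref{eq:DK}, we obtain $T_k'(Y)[x]=\tr\rho x$ and
\begin{equation}\label{eq:hess}
T_k''(Y)[x,x]=\frac1{\delta\nu}\sum_{a,n}\kappa_{an}\bigl|\langle(x-\tr\rho x)e_n,e_a\rangle\bigr|^2,\qquad\kappa_{an}:=\frac{f'(y_a)-f'(y_n)}{y_a-y_n}.
\end{equation}

\emph{Step 1: the smaller ranks.} We claim that
\begin{equation}\label{eq:nu}
\nu\geq2^{k-h-14}.
\end{equation}
Note that $f(y)\leq f'(y)$ for $y\leq1$. So either $y_1\geq1$ or $\nu\geq2^k$, and in both cases $\nu\geq1$. Hence we may assume that $l:=k-h-14>0$. If $y_{2^l}\geq1$, then $\nu\geq2^l$ and we are done. Otherwise
\[
2^k=\sum_nf(y_n)\leq\sum_{n\leq2^l}(y_n)_++\nu.
\]
As $l$ does not overtake $k$, \eqref{eq:delta} gives $T_l-T\leq\frac32(x_l-x_k)\leq48\cdot2^{(k-l)/2}\delta$. By \eqref{eq:soft},
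\[
\sum_{n\leq2^l}(y_n)_+\leq\frac{2^l}\delta\bigl(2\delta_l+(T_l-T)_+\bigr)\leq50\cdot2^{-(k-l)/2}\,2^k\leq2^{k-1}.
\]
Thus $\nu\geq2^{k-1}$, and \eqref{eq:nu} follows.

We now have $0\leq\rho\leq2^{h+14-k}I$ and $\tr\rho=1$. For each $l\leq k$, Lemma~\ref{lem:basic}(iii) applied to $R=2^{l-h-14}\rho$ yields
\begin{equation}\label{eq:var}
\sum_i(\tr\rho z_i)^2\leq4^{h+14}m_l.
\end{equation}
This proves the first assertion.

\emph{Step 2: the larger ranks.} Put $k':=k+h$. If $k'\leq l\leq K$, then $l$ does not overtake $k$, so $T-T_l\geq4(\delta_k+\dots+\delta_{l-1})$. By \eqref{eq:soft} and \eqref{eq:delta},
\begin{equation}\label{eq:gap}
T-\lambda_{2^l}\geq\delta_k+\dots+\delta_{l-1}\geq\tfrac15(\delta_k+\dots+\delta_{l+1}).
\end{equation}
Let $P$ be the projection onto the span of those $e_n$ for which $y_n>0$. Then $\rank P\leq2^{k'}$. This follows from \eqref{eq:gap} if $k'\leq K$, and it is trivial otherwise.

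Put $g_n:=\delta+(T-\lambda_n)_+$. For $n\leq2^{k'}$ we have $m(k',n)\leq\delta_{k'}\leq2^hg_n$. For $2^l<n\leq2^{l+1}$ with $l\geq k'$ we have $m(k',n)\leq5g_n$ by \eqref{eq:gap}. Since $|z|_{m,k'}\leq1$, it follows that
\begin{equation}\label{eq:speed}
\sum_n\frac{\sum_i\|Pz_ie_n\|^2}{g_n}\leq5\cdot2^h\,2^{k'}=5\cdot4^h2^k.
\end{equation}

\emph{Step 3: the second derivative.} Let $y_a\geq y_n$. If $y_a\leq0$, then $\kappa_{an}=0$. Otherwise $\kappa_{an}\leq2$, and also $\kappa_{an}\leq1/|y_n|$ if $y_n<0$, so that $\kappa_{an}\leq3\delta/g_n$. Therefore for all $a$ and $n$
\[
0\leq\kappa_{an}\leq3\delta\Bigl(\frac{\mathbf 1_{\{y_a>0\}}}{g_n}+\frac{\mathbf 1_{\{y_n>0\}}}{g_a}\Bigr),\qquad\sum_n\kappa_{nn}\leq2\rank P.
\]
By \eqref{eq:hess},
\[
\sum_iT_k''(Y)[z_i,z_i]\leq\frac{12}\nu\sum_{n}\frac{\sum_i\|Pz_ie_n\|^2}{g_n}+\frac{4\rank P}{\delta\nu}\sum_i(\tr\rho z_i)^2.
\]
It remains to insert \eqref{eq:nu}, \eqref{eq:speed}, and \eqref{eq:var} with $l=k$, and to recall that $m_k\leq\delta$.
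\end{proof}

\subsection{A supermartingale}
We now combine the scales. If $k$ is overtaken by a distant $l$, then its drift may be large, but its weight in the potential is much smaller than that of $l$.

\begin{proof}[Proof of Proposition~\ref{prop:core}]
Let $v>0$ be a universal constant, to be chosen below. Put $q_j:=2^{j+2}$, and for $k\in I_j$ define
\[
u_k(t):=\frac{T_k(M_t)-x_k-vS_t}{b_j},\qquad\Phi_t:=\sum_j\sum_{k\in I_j}\bigl(u_k(t)\bigr)_+^{q_j}.
\]
Here and below only indices $k\leq K$ are used. As $T_k(0)<0$, we have $\Phi_0=0$. Let $\tau$ be the first time at which $u_k\geq1$ for some $k$.

Fix $t<\tau$. Let $k\in I_j$ satisfy $u_k>0$, and suppose that $l\in I_{j'}$ overtakes $k$ at $M_t$. Then $b_{j'}u_l>\frac12|x_l-x_k|$. If $j'\neq j$, then the sum defining $|x_l-x_k|$ contains the term $8\delta_r$, where $r=\max I_{j'-1}$ for $l>k$ and $r=\max I_{j'}$ for $l<k$. In both cases $\delta_r\geq b_{j'}$, so $u_l>1$, which is impossible. Hence $l\in I_j$.

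On $I_j$ all the weights $\delta_r$ are at least $2^{-j}b_j$, so $u_k<u_l-4|l-k|2^{-j}$. As $u_l<1$, we get
\[
u_k\leq u_l\exp\bigl(-4|l-k|2^{-j}\bigr).
\]
Let $l(k)$ be a most distant index which overtakes $k$, or $l(k)=k$ if there is none. Put $h_k:=1+|l(k)-k|$. If $s\in\{q_j-1,q_j-2\}$, then $s\geq2^{j+1}$, and hence
\[
16^{h_k}u_k^s\leq16\,(16e^{-8})^{|l(k)-k|}u_{l(k)}^s\leq16\cdot2^{-|l(k)-k|}u_{l(k)}^s.
\]
Summing over $k$ gives
\begin{equation}\label{eq:charge}
\sum_{k\in I_j,\ u_k>0}16^{h_k}u_k^s\leq48\sum_{k\in I_j}(u_k)_+^s.
\end{equation}

Apply It\^o's formula to $\Phi$, and use Lemma~\ref{lem:local} with $h=h_k$ for the noise $z(t)/\|z(t)\|_m$. By \eqref{eq:b} and $q_j2^{-j}=4$, the drift of $\Phi$ on $[0,\tau)$ is at most $D_t\ud S_t$, where
\[
D_t=\sum_j\frac{q_j}{b_j}\sum_{k\in I_j,\ u_k>0}\Bigl[\bigl(\tfrac12C_116^{h_k}-v\bigr)u_k^{q_j-1}+2C_116^{h_k}u_k^{q_j-2}\Bigr].
\]
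Take $v:=24C_1+96C_1/\eps$ with $0<\eps<1$. By \eqref{eq:charge} and $q_j/b_j\leq4^{j+1}$,
\[
D_t\leq96C_1\sum_j\frac{q_j}{b_j}\sum_{k\in I_j}(u_k)_+^{q_j-2}\Bigl(1-\frac{u_k}\eps\Bigr)\leq384C_1\sum_{j\geq0}8^j\eps^{2^{j+1}}.
\]
Choose $\eps$ so small that the last expression is at most $\frac1{16}$.

Then $\Phi_{t\wedge\tau}-\frac1{16}S_{t\wedge\tau}$ is a local supermartingale which is bounded from below. Therefore $\E\Phi_{t\wedge\tau}\leq\frac1{16}$. As $\Phi_\tau\geq1$ on $\{\tau<\infty\}$, we obtain $\Prob(\tau<\infty)\leq\frac1{16}$. On $\{\tau=\infty\}$, \eqref{eq:soft} gives for all $t$
\[
\lambda_1(M_t)\leq T_0(M_t)+2\delta_0\leq x_0+v+b_0+2\delta_0.
\]
The right-hand side is bounded by a universal constant by \eqref{eq:delta}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}
Write $M^\star:=\sup_t\|M_t\|$. In Steps 1--3 the process $z$ lives on a fixed finite dimensional subspace.

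\emph{Step 1: removing self-adjointness.} Let $J_1$ and $J_2$ be partial isometries with this subspace as initial space and with orthogonal ranges. The noise $J_1zJ_2^*+J_2z^*J_1^*$ is self-adjoint, and its norm is at most $2\|z\|_m$. The largest eigenvalue of its integral is $\|M_t\|$. So, with $C_2:=2C_0$, Proposition~\ref{prop:core} gives $\Prob(M^\star\geq C_2)\leq\frac1{16}$ whenever $S_\infty\leq1$.

We may rescale this estimate, start it at a stopping time $\sigma$, and condition on any event in $\mathcal F_\sigma$. Thus for stopping times $\sigma\leq\sigma'$ with $S_{\sigma'}-S_\sigma\leq a^2$,
\begin{equation}\label{eq:cond}
\Prob\Bigl(\sup_{\sigma\leq t\leq\sigma'}\|M_t-M_\sigma\|\geq C_2a\,\Big|\,\mathcal F_\sigma\Bigr)\leq\frac1{16}.
\end{equation}

\emph{Step 2: Gaussian tails.} Let $S_\infty\leq1$ and $n\geq1$. Put $\sigma_0=0$. Let $\sigma_{r+1}$ be the first time after $\sigma_r$ at which either $\|M_t-M_{\sigma_r}\|$ reaches $C_2/\sqrt n$ or $S_t-S_{\sigma_r}$ reaches $1/n$. If $M^\star>2C_2\sqrt n$, then $\sigma_{2n}<\infty$. The second alternative can occur at most $n$ times, so the first one occurs in at least $n$ of the first $2n$ steps. By \eqref{eq:cond},
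\begin{equation}\label{eq:tail}
\Prob\bigl(M^\star>2C_2\sqrt n\bigr)\leq\binom{2n}n16^{-n}\leq4^{-n}.
\end{equation}

\emph{Step 3: moments.} We use Burkholder's good-$\lambda$ method \cite{Bu}. Now $S_\infty$ is arbitrary. Let $n=\lceil p\rceil$, $\eps=(2C_2\sqrt n)^{-1}$, and $\lambda>0$. Apply \eqref{eq:tail} conditionally, starting at the first time at which $\|M_t\|=\lambda$ and stopping when $S$ has grown by more than $\eps^2\lambda^2$. This gives
\[
\Prob\bigl(M^\star>2\lambda,\ S_\infty^{1/2}\leq\eps\lambda\bigr)\leq4^{-n}\,\Prob(M^\star\geq\lambda).
\]
By stopping we may assume that $M$ is bounded. Integration in $\lambda$ yields
\[
2^{-p}\,\E(M^\star)^p\leq\eps^{-p}\,\E S_\infty^{p/2}+4^{-n}\,\E(M^\star)^p.
\]
Since $4^{-n}\leq2^{-p-1}$, \eqref{eq:BDG} follows.

\emph{Step 4: infinite dimensions.} Let $E_N$ be finite rank projections increasing to $I$. Put $z^N:=E_NzE_N$ and $M^N:=\int z^N\ud W$. Let $m'$ be given by Lemma~\ref{lem:approx}. By dominated convergence, $\int_0^t\|z-z^N\|_{m'}^2\ud s\to0$ a.s.\ for every $t$. Apply Step 3 with $m'$ to the suitably stopped differences $M^N-M^{N'}$. It shows that $M^N$ converges in norm, locally uniformly in $t$, in probability. The limit is continuous and $\mathcal K(H)$-valued, and it equals $\int z\ud W$ by Lemma~\ref{lem:basic}(ii). As $\|z^N\|_m\leq\|z\|_m$, \eqref{eq:BDG} follows from Fatou's lemma. \qed

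\section{Lower bounds}\label{sec:lower}

In this section we show that the norms $\|\cdot\|_m$ account for all bounds on elementary integrals.

\begin{theorem}\label{thm:lower}
Let $\mathcal Z$ be a family of noises with $\Gamma(\mathcal Z)<\infty$. Then there is a probability measure $m$ such that $\|z\|_m\leq4\Gamma(\mathcal Z)$ for all $z\in\mathcal Z$. Consequently, for every family of noises,
\[
\Gamma(\mathcal Z)\eqsim\inf_m\sup_{z\in\mathcal Z}\|z\|_m.
\]
\end{theorem}

Call a function $V$ on the self-adjoint operators of a finite dimensional space \emph{admissible} if it is convex, invariant under unitary conjugation, nondecreasing in the operator order, and $1$-Lipschitz in the operator norm. The largest eigenvalue is admissible. For the proof we will need the following lemma, which is a form of second order perturbation theory.

\begin{lemma}\label{lem:step}
Let $\Pi_0,\dots,\Pi_L$ be mutually orthogonal projections with sum $I$ and with $\rank\Pi_l\geq\rank\Pi_0\geq1$. Let $Y=\lambda I-\sum_{l\geq1}g_l\Pi_l$, where $g_l>0$. Let $X$ be a Gaussian operator with $X=\Pi_0X(I-\Pi_0)$, and put
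\[
u:=\frac1{\rank\Pi_0}\sum_{l\geq1}\frac{\E\|X\Pi_l\|_2^2}{g_l}.
\]
Then for every admissible $V$ and $0<t\leq1$
\[
\E V\bigl(Y+\sqrt t\,(X+X^*)\bigr)\geq V\bigl(Y+tu(2\Pi_0-I)\bigr)-ct^{3/2}.
\]
The constant $c$ depends only on the law of $X$, an upper bound for $\|Y\|$, and a lower bound for the $g_l$.
\end{lemma}

\begin{proof}
Put $G:=\sum_{l\geq1}g_l^{-1}\Pi_l$ and $\Xi:=GX^*-XG$. Then $\Xi^*=-\Xi$ and $[Y,\Xi]=-(X+X^*)$. Taylor's formula in $\sqrt t$ gives
\[
e^{-\sqrt t\,\Xi}\bigl(Y+\sqrt t\,(X+X^*)\bigr)e^{\sqrt t\,\Xi}=Y+tQ+\mathcal R,\qquad\E\|\mathcal R\|\leq ct^{3/2},
\]
where
\[
Q=\tfrac12[X+X^*,\Xi]=XGX^*-\tfrac12(X^*XG+GX^*X).
\]
The unitaries that commute with all the $\Pi_l$ fix $Y$. Averaging $\E Q$ over this group, we obtain
\[
\overline Q=u\Pi_0-\sum_{l\geq1}\frac{\E\|X\Pi_l\|_2^2}{g_l\rank\Pi_l}\,\Pi_l\geq u(2\Pi_0-I).
\]
By unitary invariance, the Lipschitz property, and Jensen's inequality, the left-hand side in the lemma is at least $V(Y+t\overline Q)-ct^{3/2}$. It remains to use monotonicity.
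\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The last assertion follows from the first one, Theorem~\ref{thm:upper}, and Lemma~\ref{lem:basic}(i). Write $\Gamma=\Gamma(\mathcal Z)$. We may assume that $\mathcal Z$ contains a nonzero noise. Fix $K\geq0$.

\emph{Step 1: choice of the gaps.} For $0\leq k\leq K$ let $\mathcal D_k$ be the set of all sequences
\[
a_n=\sum_i\|Py_ie_n\|^2,\qquad1\leq n\leq2^K,
\]
where $y\in\mathcal Z$ or $y^*\in\mathcal Z$, $\rank P\leq2^k$, and $(e_n)$ is orthonormal. Rank one integrands show that the suprema \eqref{eq:weak} are $\lesssim\Gamma^2$ on $\mathcal Z$. Hence $\mathcal D_k$ is bounded.

For positive numbers $m_k,\dots,m_K$ consider
\[
v_k:=\sup_{a\in\mathcal D_k}2^{-k}\sum_{n\leq2^K}\frac{a_n}{m(k,n)}.
\]
As a function of $m_k$, it is continuous, it tends to $\infty$ at $0$, and it tends to $0$ at $\infty$. It does not involve $m_0,\dots,m_{k-1}$. So we can choose $m_K,m_{K-1},\dots,m_0>0$ successively in such a way that
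\begin{equation}\label{eq:greedy}
v_k=1,\qquad0\leq k\leq K.
\end{equation}
We will show that $\Sigma:=m_0+\dots+m_K\leq16\Gamma^2$.

\emph{Step 2: a deterministic path of spectra.} Let $H_0\subset H$ have the orthonormal basis $f_1,\dots,f_{2^{K+1}}$. Let $F_l$ be the projection onto the span of $f_1,\dots,f_{2^l}$. On $H_0$ define
\[
Y(k,s):=s(2F_k-I)+\sum_{l=k+1}^Km_l(2F_l-I),\qquad0\leq s\leq m_k.
\]
Then $Y(K,0)=0$, $Y(k,m_k)=Y(k-1,0)$ for $k\geq1$, and $\lambda_1(Y(0,m_0))=\Sigma$. For $s>0$ the operator $Y(k,s)$ is as in Lemma~\ref{lem:step}, with $\Pi_0=F_k$. The other projections are $F_{l+1}-F_l$, $k\leq l\leq K$, and the corresponding gaps are $2(s+m_{k+1}+\dots+m_l)$. In particular, the gap at the vector $f_{2^k+n}$ is at most $2m(k,n)$.

For each $k$ choose $y$, $P$, and $(e_n)$ with $2^{-k}\sum_na_n/m(k,n)\geq\frac12$. Let $J_1$ be a partial isometry which maps the range of $P$ into that of $F_k$. Let $J_2$ be the partial isometry with $J_2f_{2^k+n}=e_n$ for $n\leq2^K$ and with no other initial vectors. Put
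\[
X_k:=\sum_iJ_1y_iJ_2\,W^i_1.
\]
Then $X_k=F_kX_k(I-F_k)$ and $\E\|X_kf_{2^k+n}\|^2=a_n$. Hence the number $u=u(k,s)$ in Lemma~\ref{lem:step} is at least $\frac14$.

Fix $0<\eta<1$ and a large integer $N$. For $k=K,\dots,0$ let $s$ pass from $\eta m_k$ to $m_k$ in $N$ equal steps. To a step from $s$ to $s+\Delta$ assign the time $\Delta/u(k,s)\leq4\Delta$. Enumerate all the steps by $r=1,\dots,R$, and let $k_r$ and $t_r$ be their scales and times. Then $\sum_rt_r\leq4\Sigma$.

\emph{Step 3: the integrands.} Put $V_R:=\lambda_1$, and define backwards
\[
V_{r-1}(Y):=\max_U\E V_r\bigl(Y+\sqrt{t_r}\,U(X_{k_r}+X_{k_r}^*)U^*\bigr),
\]
where $U$ runs over the unitaries of $H_0$. By induction every $V_r$ is admissible. Apply Lemma~\ref{lem:step} at each step, with $U=I$. At the beginning of each scale use $\|Y(k,\eta m_k)-Y(k,0)\|=\eta m_k$. This gives
\[
V_0(0)\geq(1-\eta)\Sigma-c'N^{-1/2},
\]
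where $c'$ does not depend on $N$.

Choose Borel maximizers $U_r(Y)$. Start from $Y_0=0$ and put
\[
Y_r:=Y_{r-1}+U_r(Y_{r-1})\,(\xi_r+\xi_r^*)\,U_r(Y_{r-1})^*.
\]
Here $\xi_r$ is the increment of $\sum_iJ_1y_iJ_2W^i$ over the $r$-th of $R$ consecutive time intervals of lengths $t_1,\dots,t_R$, with the data chosen for the scale $k_r$. Then $\E\lambda_1(Y_R)=V_0(0)$. For each $r$ either $\xi_r$ or $\xi_r^*$ comes from a noise in $\mathcal Z$. Therefore $Y_R=\mathcal I+\mathcal I^*$, where $\mathcal I$ is an elementary integral of $\mathcal Z$ over a time at most $4\Sigma$. Consequently
\[
V_0(0)\leq2\,\E\|\mathcal I\|\leq4\sqrt\Sigma\,\Gamma.
\]
Letting $N\to\infty$ and then $\eta\to0$, we obtain $\Sigma\leq16\Gamma^2$.

\emph{Step 4: passing to the limit.} Extend the sequences of Step 1 by zero and let $K\to\infty$. Along a subsequence they converge coordinatewise to a sequence $m$ with $\sum_km_k\leq16\Gamma^2$. Each sum in \eqref{eq:def2} is finite in length, so \eqref{eq:greedy} gives $|z|_{m,k}\leq1$ and $|z^*|_{m,k}\leq1$ for all $k$ and all $z\in\mathcal Z$. Increase $m_0$ until the total mass equals $16\Gamma^2$, and normalize.
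\end{proof}

This answers the third question of the introduction.

\begin{corollary}\label{cor:complete}
Let $\varrho$ be a $[0,\infty]$-valued functional on noises with the ideal property $\varrho(AzB)\leq\|A\|\|B\|\varrho(z)$. Assume that $\E\|\int_0^1z\ud W\|\leq1$ for every finite dimensional predictable step process with $\varrho(z(s))\leq1$ everywhere. Then there is a probability measure $m$ such that
\[
\|z\|_m\leq4\varrho(z)\quad\text{for all noises }z.
\]
\end{corollary}

\begin{proof}
The family $\mathcal Z=\{z:\varrho(z)\leq1\}$ satisfies $\Gamma(\mathcal Z)\leq1$. Apply Theorem~\ref{thm:lower} and use homogeneity.
\end{proof}

\section{Integrators in the operator norm}\label{sec:integrators}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The estimate \eqref{eq:main} and part (i) follow from Theorems~\ref{thm:upper} and \ref{thm:lower} and Lemma~\ref{lem:basic}(i).

Let us prove (ii). Assume that $\mm(z)=\infty$, so that $\Gamma(z)=\infty$. Let $z^N=E_NzE_N$ be as above. Then $\Gamma(z^N)<\infty$, since $z^N$ is finite dimensional. By \eqref{eq:weak}, each elementary integral of $z$ is the $L^2$-limit of the corresponding integrals of $z^N$. Hence $\Gamma(z^N)\to\infty$.

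Choose an elementary integral $\mathcal I$ of $z^N$ on $[0,1]$ with $\E\|\mathcal I\|\geq\frac12\Gamma(z^N)$. It is also an elementary integral of $z$. By (i) and \eqref{eq:main} we have $\E\|\mathcal I\|^2\lesssim\Gamma(z^N)^2$. The Paley-Zygmund inequality now gives
\[
\Prob\bigl(\|\mathcal I\|\geq\tfrac14\Gamma(z^N)\bigr)\geq c
\]
with a universal $c>0$.

By scaling, for every $j\geq1$ there is an elementary integral $\mathcal I_j$ of $z$ over $(2^{-j},2^{1-j}]$ with $\Prob(\|\mathcal I_j\|\geq j)\geq c$, which depends only on the increments of $(W^i)$ in this interval. After multiplying from the left by partial isometries, we may assume that the $\mathcal I_j$ take values in mutually orthogonal finite dimensional subspaces $H_j$. Let $A$ and $B$ be the concatenations of their integrands. Then $\langle M_1e,f\rangle=\langle\mathcal I_je,f\rangle$ for $f\in H_j$. The $\mathcal I_j$ are independent, so by the Borel-Cantelli lemma $\sup_j\|\mathcal I_j\|=\infty$ a.s. Thus a.s.\ no bounded operator has the matrix entries of $M_1$.
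\end{proof}

\begin{remark}
The proof shows that $\mm(z)<\infty$ if and only if the elementary integrals of $z$ on $[0,1]$ are bounded in probability in the operator norm. So $\mm(z)<\infty$ is exactly the good integrator condition of Bichteler and Dellacherie for two-sided operator-valued integrands.
\end{remark}

\begin{remark}
With \eqref{eq:BDG} at hand, the usual Picard iteration works in the operator norm. Let $\sigma$ map $X_0+\mathcal K(H)$ into the noises with finite $\|\cdot\|_m$, and let $\|\sigma(X)-\sigma(X')\|_m\leq L\|X-X'\|$. Then $\mathrm dX=\sigma(X)\ud W$ has a unique norm continuous solution in $X_0+\mathcal K(H)$. This applies to the flow equation $\mathrm dX=\mathrm dZ\,X$ whenever $\mm(z)<\infty$.
\end{remark}

\section{Martingales with jumps}\label{sec:jumps}

We identify an operator $x$ with the noise $(x,0,0,\dots)$. Then \eqref{eq:def} becomes
\begin{equation}\label{eq:single}
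\|x\|_m^2=\sup_{k\geq0}\frac1{2^km_k}\sum_{n\leq2^k}s_n(x)^2.
\end{equation}
The following bound uses both local characteristics. Its constant does not depend on the dimension.

\begin{theorem}\label{thm:jumps}
Let $M$ be a c\`adl\`ag local martingale with $M_0=0$ which lives on a finite dimensional subspace. Let $M^c=\int z\ud W$ be its continuous part, and let $\nu^M$ be the compensator of its jump measure. Then for every probability measure $m$
\[
\E\sup_{t\geq0}\|M_t\|^2\lesssim\E\int_0^\infty\|z(s)\|_m^2\ud s+\E\int\|x\|_m^2\ud\nu^M(s,x).
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:upper} we may assume that $M$ is purely discontinuous. We may also assume that $\|\cdot\|_m$ is finite on the operators in question, since otherwise it is infinite on all nonzero ones. We follow Pisier's renorming argument \cite{Pis}.

A Paley-Walsh martingale $\sum_n\eps_nx_n$ is a Brownian integral sampled at the successive times at which the Brownian motion has moved by $1$. So \eqref{eq:BDG} gives $\E\|\sum_n\eps_nx_n\|^2\leq c\sum_n\E\|x_n\|_m^2$ with a universal $c$. Define
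\[
U(y):=\sup\Bigl\{\E\Bigl\|y+\sum_n\eps_nx_n\Bigr\|^2-2c\sum_n\E\|x_n\|_m^2\Bigr\},
\]
where the supremum is over all finite Paley-Walsh martingales. Then $U$ is convex and $\|y\|^2\leq U(y)\leq2\|y\|^2$. Concatenating martingales, we get
\[
U(y+x)+U(y-x)-2U(y)\leq4c\|x\|_m^2.
\]
A mollification $\widetilde U$ of $U$ is convex and satisfies the same inequality. Hence
\[
\widetilde U(y+x)-\widetilde U(y)-\widetilde U'(y)[x]\leq4c\|x\|_m^2.
\]
It\^o's formula, localization, and Fatou's lemma give $\E\widetilde U(M_t)\leq\widetilde U(0)+4c\,\E\sum_s\|\Delta M_s\|_m^2$. Now remove the mollification, and use Doob's inequality and the definition of $\nu^M$.
\end{proof}

\begin{corollary}
Let $\|\cdot\|_{\mathcal J}$ be a unitarily invariant norm on the finite rank operators, and let $\varphi(n)$ be the norm of a projection of rank $n$. Let $T\in[0,\infty]$ be the best constant such that
\[
\E\Bigl\|\sum_nd_n\Bigr\|^2\leq T^2\sum_n\E\|d_n\|_{\mathcal J}^2
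\]
for all finite dimensional martingale difference sequences. Then
\[
T^2\eqsim\sum_{k\geq0}\frac1{\varphi(2^k)^2}.
\]
\end{corollary}

\begin{proof}
We have $s_n(x)\leq\|x\|_{\mathcal J}/\varphi(n)$. The numbers $\beta_k:=2^{-k}\sum_{n\leq2^k}\varphi(n)^{-2}$ satisfy $\sum_k\beta_k\leq2\sum_k\varphi(2^k)^{-2}$. The upper bound follows from \eqref{eq:single} and Theorem~\ref{thm:jumps} with $m_k$ proportional to $\beta_k$.

Conversely, let $\mathcal Z=\{P_k/\varphi(2^k):k\geq0\}$, where $P_k$ is a projection of rank $2^k$. Then $\Gamma(\mathcal Z)\leq T$. If $T<\infty$, Theorem~\ref{thm:lower} and \eqref{eq:single} give a probability measure $m$ with $\varphi(2^k)^{-2}\leq16T^2m_k$ for all $k$. Sum over $k$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}[Conditions on the variance]
Let $V=\sum_i(z_iz_i^*+z_i^*z_i)$. Lemma~\ref{lem:basic}(iv), with $m_k$ proportional to $2^{-k}\sum_{n\leq2^k}s_n(V)$, gives
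\begin{equation}\label{eq:macaev}
\mm(z)^2\leq2\sum_n\frac{s_n(V)}n.
\end{equation}
So $Z$ is an integrator as soon as $V$ belongs to the Macaev ideal, which contains all Schatten classes with finite exponent. For trace class $V$ the right-hand side is $\lesssim\|V\|\log(e\tr V/\|V\|)$, which is the familiar intrinsic dimension factor.

The bound \eqref{eq:macaev} is sharp for the diagonal noise $Z=\mathrm{diag}(b_nW^n)$, $b_1\geq b_2\geq\dots\geq0$, which appears in the examples of \cite{Sk,GP}. Indeed, coordinate projections give $b_{2^k}^2\leq m_k\|z\|_m^2$, so
\[
\mm(z)^2\eqsim\sum_n\frac{b_n^2}n.
\]
If $b_n^2=1/\log(en)$, then $Z_t$ is a.s.\ a bounded operator, but $Z$ is not an integrator.
\end{example}

\begin{example}[Matrix Brownian motions]
Let $Z=\bigoplus_{j\geq0}a_j2^{-j/2}G_j$, where the $G_j$ are $2^j\times2^j$ matrices of independent Brownian motions. We claim that
\[
\sum_ja_j^2\leq\mm(z)^2\leq36\sum_ja_j^2.
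\]
Let $\Pi_j$ be the projection onto the $j$-th block, and put $t_j=\tr P\Pi_j$. Then $\sum_iz_i^*Pz_i=\sum_ja_j^2t_j2^{-j}\Pi_j$, and the same holds for $z^*$. The choice $P=\Pi_k$ gives the lower bound.

For the upper bound take $m_l=c\sum_ja_j^22^{-|l-j|/2}$, where $c^{-1}\leq6\sum_ja_j^2$. If $\rank P\leq2^k$, then $t_j\leq2^j$ and $\sum_jt_j\leq2^k$. So the sum over $n$ in \eqref{eq:def} is at most
\[
\sum_ja_j^2t_j2^{-j}\sum_{n\leq2^j}\frac1{m(k,n)}\leq\frac1c\Bigl(\sum_{j\leq k}2^{(k+j)/2}+2\sum_{j>k}t_j\Bigr)\leq\frac{6\cdot2^k}c.
\]

A single block gives a dimension-free inequality for matrix Brownian motion, in agreement with \cite{BS}. Sparse sequences $(a_j)$ give integrators for which $s_n(V)$ tends to zero as slowly as we please. Finally, each noise $2^{-j/2}G_j$ has $\mm\leq6$, but no single $m$ serves all $j$. Thus there is no best inequality among \eqref{eq:BDG}.
\end{example}

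\begin{example}[Amplification]
Here the interaction of distant scales in \eqref{eq:def} matters. Let $\beta_1\geq\beta_2\geq\dots\geq0$ be summable, let $g_t=(\beta_i^{1/2}W^i_t)_i\in\ell^2$, and let $\dim H_1=2^L$. Define $Z_t:H_1\to\ell^2\otimes H_1$ by $Z_te=g_t\otimes e$. Then $\E\|Z_1\|^2=\sum_i\beta_i$. With $j_i=\lceil\log_2i\rceil$ we have
\[
\mm(z)^2\eqsim\sum_i\beta_i\max\Bigl\{1,\frac{L+1}{j_i+1}\Bigr\}.
\]
Indeed, $\sum_iz_iPz_i^*=\mathrm{diag}(\beta)\otimes P$ for projections $P$ in $H_1$. Hence
\[
|z^*|_{m,k}^2=\sum_i\frac{\beta_i}{m_k+\dots+m_{k+j_i}},\qquad k\leq L.
\]
Averaging over $0\leq k\leq L$ and Jensen's inequality give the lower bound. For the upper bound take $3m_k=(L+1)^{-1}\mathbf 1_{\{k\leq L\}}+2^{L-k}\mathbf 1_{\{k\geq L\}}$. The last display handles $|z^*|_{m,k}$ for $k\leq L$, and Lemma~\ref{lem:basic}(iv) handles the remaining terms.
\end{example}

\appendix
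\section{Finite dimensional approximation}\label{sec:app}

Let $E_N$ be finite rank projections increasing to $I$, and let $z^N=E_NzE_N$.

\begin{lemma}\label{lem:approx}
For every probability measure $m$ there is a probability measure $m'$ such that $\|\cdot\|_{m'}\leq2\|\cdot\|_m$, and such that $\|z-z^N\|_{m'}\to0$ whenever $\|z\|_m<\infty$.
\end{lemma}

\begin{proof}
Choose a nondecreasing sequence $1\leq\omega_k\to\infty$ with $\sum_k\omega_km_k\leq2$. Let $m'_k$ be proportional to $\omega_km_k+2^{-k}$. Then $m'(k,n)\geq\frac14\omega_km(k,n)$. So $|y|_{m',k}\leq2\omega_k^{-1/2}\|y\|_m$ for every noise $y$, which proves the first assertion.

Let $\|z\|_m<\infty$. Since $\|z-z^N\|_m\leq2\|z\|_m$, it suffices to prove that $|z-z^N|_{m',k}\to0$ for each fixed $k$; the adjoint is treated in the same way. By Lemma~\ref{lem:basic}(iv) it is enough to show that $\|\sum_iy_iy_i^*\|\to0$ for $y=(I-E_N)z$ and for $y=E_Nz(I-E_N)$.

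Put $V=\sum_iz_iz_i^*$. For $\rank P\leq2^k$, \eqref{eq:def2} gives
\[
2^{-k}\tr PV\leq\|z\|_m^2\sum_{l\geq k}m_l.
\]
Hence $V$ is bounded and compact. Thus $\|(I-E_N)V(I-E_N)\|\to0$, which settles the first case. In the second case the operators $V_N=\sum_iz_i(I-E_N)z_i^*$ decrease weakly to $0$ and are dominated by $V$. For every $R$
\[
\|V_N\|^{1/2}\leq\|E_RV_NE_R\|^{1/2}+\|(I-E_R)V(I-E_R)\|^{1/2}.
\]
Let $N\to\infty$ and then $R\to\infty$.
\end{proof}

\end{document}
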